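\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ph}{\mathcal{P}_h}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\up}{{\uparrow}}
\newcommand{\delbar}{\bar{\partial}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Vortices, periodic orbits and monopoles on fibered 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Following a proposal of D Salamon, M Usher associated Floer groups to a
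3--manifold fibered over $S^1$, using the action of the monodromy on the
moduli space of degree $d$ vortices on the fiber. For fibers of genus
$g\geq 2$, we prove Salamon's conjecture that these are monopole Floer
groups whenever $d\geq g$ or $d<g/2$, with integral and with twisted
coefficients. The proof identifies a chain complex for the vortex theory
with the periodic Floer complex. The identification respects the action of
$U$ unless $d=g$. For $d=g=2$ we show that the $U$--equivariant form of the
conjecture is false.
\end{abstract}

\maketitle

\section{Background and summary of results}

A closed oriented 3--manifold $Y$ which fibers over the circle carries three
Floer theories of quite different origins. One is the monopole Floer homology
$HM$ of Kronheimer and Mrowka \cite{KM}. Another is periodic Floer homology
$HP$ (see Hutchings \cite{H} and Hutchings and Sullivan \cite{HS}), which is
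built from periodic orbits of the monodromy and embedded pseudoholomorphic
curves in $\R\times Y$. Lee and Taubes \cite{LT} proved that these two agree.
The third was proposed by Salamon \cite{Sal}. The monodromy acts
symplectically on the moduli space of $U(1)$ vortices on the fiber $\Sigma$,
which is a symmetric product $S^d\Sigma$, and one takes the fixed point Floer
homology of this action. An adiabatic limit calculation led Salamon to
conjecture that the result is again monopole Floer homology. The theory was
developed by Usher \cite{U} and by Perutz \cite{P1}.

We use the notation of \cite{U}. Let $f\colon Y\to S^1$ have connected fibers
of genus $g\geq2$. Let $h\in H_1(Y;\Z)$ have degree $d=h\cap[\Sigma]\geq1$,
let $c\in H^2(Y;\R)$ be positive on the fiber, and let $\tau>2\pi d$. The class
$h$ determines a spin$^c$ structure $s_h$ with
$c_1(s_h)=e(T^{vt}Y)+2PD(h)$. Let $K\subset H_2(Y;\Z)$ be the kernel of
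$c_1(s_h)$, let $R$ be a commutative ring, and let
$\Lambda=\tilde\Lambda_{h,c}$ be the Novikov completion of $R[K]$ with respect
to $c$. For each $\Lambda$--algebra $A$ the vortex construction gives a group
$HF(Y,f,h,c,\tau;A)$, and Salamon's conjecture takes the form
\begin{equation}\label{conj}
HF(Y,f,h,c,\tau;A)\cong HM(Y,s_h,\eta(h,c,\tau);A),
\end{equation}
where $\eta(h,c,\tau)=4\tau c+2\pi c_1(s_h)$ is the class of the perturbing
2--form.

Usher proved one consequence of \eqref{conj}: if $d\geq g-1$ or $d<(g+1)/2$,
then $HF$ is independent of $\tau$, and for $d\neq g-1$ it depends on $c$ only
through the coefficients \cite[Theorem 1.1]{U}. Further evidence includes
Salamon's comparison of Euler characteristics, the calculation for
$S^1\times\Sigma$ by Mu\~noz and Wang \cite{MW}, the four-dimensional analogue
in \cite{U0}, and the work of Perutz \cite{P3} and Lekili \cite{Lek} on broken
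fibrations. When $d=1$ the symmetric product is $\Sigma$ itself, and the
question is one about $HP$, to which \cite{LT} applies. We know of no earlier
proof of \eqref{conj}, for general monodromy, in any degree $d\geq2$.

Unless we say otherwise, we assume throughout that
\begin{equation}\label{range}
d\geq g\qquad\text{or}\qquad d<g/2.
\end{equation}
Then $\langle c_1(s_h),[\Sigma]\rangle=2(d-g+1)$ is nonzero, and we write
$c_0=\pm c_1(s_h)$, with the sign that makes $c_0$ positive on the fiber.

\subsection{Monopole Floer homology}

\begin{theorem}\label{main}
Assume \eqref{range}. For all $c$, $\tau$ and $A$ there is an isomorphism of
relatively graded $A$--modules
\[ HF(Y,f,h,c,\tau;A)\cong HM(Y,s_h,\eta(h,c_0,\tau);A). \]
\end{theorem}

For $c=c_0$ this is \eqref{conj}. For other $c$ it becomes \eqref{conj} on
applying the change of perturbation results of \cite[Section 31]{KM}; see the
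remark following \cite[Theorem 1.1]{U}. The perturbation $\eta(h,c_0,\tau)$ is
positively monotone if $d<g-1$ and negatively monotone if $d>g-1$, and the
monopole group depends on it only through this sign. So in the range
\eqref{range} the invariance theorem of \cite{U} is strengthened to a
topological one: given $s_h$ and the sign, $HF$ does not depend on the
fibration.

A positively monotone perturbation gives the usual monopole Floer homology
\cite[Theorem 31.1.2]{KM}, which is Heegaard Floer homology by the theorem of
Kutluhan, Lee and Taubes \cite{KLT}. Hence:

\begin{cor}
If $d<g/2$, then $HF(Y,f,h,c_0,\tau;\Z)\cong HF^+(Y,s_h)$.
\end{cor}

\subsection{Relation to periodic Floer homology}

We prove Theorem \ref{main} by equating $HF$ with $HP$, a problem raised in
\cite[Section 1.4]{U}. There are two difficulties. A surface diffeomorphism
does not act differentiably on $S^d\Sigma$, and many of its fixed points there
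are not generators of the periodic Floer complex. The next result overcomes
both. Here $M\to S^1$ is the bundle of symmetric products of the fibers of
$f$, and the remaining terms are recalled in Section \ref{define}.

\begin{theorem}\label{chain}
Assume \eqref{range}. There are a closed, fiberwise positive form $\omega$ on
$Y$ in the class $c_0$, a taming form $\Omega$ on $M$ in the class $\up c_0$,
and generic almost complex structures for the two theories, such that:
\begin{itemize}
\item[(i)] the generators of $CF(\Omega)$ are exactly the admissible orbit
sets of $\omega$;
\item[(ii)] the Floer index of a path between generators equals the index $I$
of the relative homology class which it sweeps out in $Y$;
\item[(iii)] in each relative class of index one, the signed number of Floer
flowlines equals the signed number of curves in the periodic Floer
differential.
\end{itemize}
\end{theorem}

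\subsection{Module structure}

All three theories are modules over
$\mathbb{A}(Y)=\Z[U]\otimes\bigwedge^*(H_1(Y)/\mathrm{torsion})$. Usher
\cite[Section 1.2]{U} proposed that \eqref{conj} should respect this
structure.

\begin{theorem}\label{module}
\begin{itemize}
\item[(i)] The isomorphism $HF\cong HP$ obtained from Theorem \ref{chain}
respects the action of $H_1(Y)$. If $d\neq g$, it respects the action of $U$.
\item[(ii)] Let $g=2$, $Y=S^1\times\Sigma$, $h=2[S^1\times pt]$, $c=c_0$ and
$A=\Q$. Then the two sides of \eqref{conj} are not isomorphic as
$\Q[U]$--modules.
\end{itemize}
\end{theorem}

For the compatibility of the Lee--Taubes isomorphism with $U$, see
\cite{CPZ,CPPZ}.

\subsection{Remarks}

We do not prove the whole of Salamon's conjecture: the degrees
$g/2\leq d\leq g-1$ remain open. In those degrees neither of the arguments in
Section \ref{fibers} prevents a curve counted by $HP$ from degenerating to one
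which contains a fiber, and we have not determined the contribution of such
curves. We also do not compare cobordism maps.

Several of our ingredients come from earlier work. The removal of elliptic
orbits is due to Colin, Ghiggini and Honda \cite{CGH}. The correspondence
between curves and sections is that of Donaldson and Smith \cite{DS} and Usher
\cite{U0}. It and the index formula have Heegaard Floer counterparts due to
Lipshitz \cite{Lip} and Rasmussen \cite{Ras}. Perutz \cite{P2}, following
Varouchas, smoothed product forms along the diagonal; our smoothing is instead
an averaging in the manner of de Rham and Demailly \cite{Dem}. That a doubled
hyperbolic point can be perturbed away was observed in \cite[Section 1.4]{U}.
The reason that we give, namely that $\sum z_i^2$ has no critical point on
$S^m\C$ for $m\geq2$, is familiar from the work of Auroux \cite{Aur}. The energy
estimate in Proposition \ref{invariance} adapts one of L\^e and Ono \cite{LO}.

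Section \ref{model} constructs $\omega$ and $\Omega$. Sections \ref{linear} and
\ref{count} compare flowlines with curves, for an almost complex structure on
$\R\times Y$ which makes the fibers holomorphic. Section \ref{fibers} passes to
the structures used by Lee and Taubes and proves Theorems \ref{main} and
\ref{chain}. Section \ref{modsec} proves Theorem \ref{module}.

\section{Defining the complexes}\label{define}

\subsection{Symmetric products}

Write $t=f\in\R/\Z$ and $E=T^{vt}Y$, and let $j$ be a complex structure on $E$
inducing its orientation. By a \emph{chart} on $Y$ we mean smooth coordinates
$(t,z)$ with $z$ holomorphic on the fibers $\Sigma_t$. Near a divisor
$\sum m_x x$, choose a chart about each $x$. Then $t$ and the power sums
\[ P_{x,l}=\sum_{i=1}^{m_x}z_{x,i}^{\,l}\qquad(1\leq l\leq m_x) \]
are smooth coordinates on $M=\bigcup_t S^d\Sigma_t$. We denote the induced
complex structure on $T^{vt}M$ by $j$ also. Let $\Delta\subset M$ be the set of
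divisors with a repeated point, and fix a smooth metric $|\cdot|$ on $M$.

A section of $M$ sweeps out a 1--cycle in $Y$. Let $\Ph$ be the space of
sections for which this cycle represents $h$. A path $u(s,t)$ in $\Ph$ sweeps
out a 2--chain in $\R\times Y$, whose projection to $Y$ has a relative homology
class $[u]$. The map $\up\colon H^2(Y;\R)\to H^2(M;\R)$ of
\cite[Section 3.1]{U} is dual to sweeping out, so the period of $\up c$ on a
loop $u$ is $\langle c,[u]\rangle$.

Call a 2--form $\Omega$ on $M$ \emph{taming} if it is closed and
$\Omega(v,jv)>0$ for all vertical $v\neq0$. Let $X_\Omega$ be the vector field
with $dt(X_\Omega)=1$ and $\iota_{X_\Omega}\Omega=0$. The Floer complex
$CF(\Omega)$ is generated by the sections in $\Ph$ tangent to $X_\Omega$, after
a Hamiltonian perturbation if they are degenerate. Its differential runs from
$s=-\infty$ to $s=+\infty$, and counts index one solutions of
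\begin{equation}\label{floer}
\partial_su+j'\bigl(\partial_tu-X_\Omega(u)\bigr)=0,
\end{equation}
where $j'$ is a generic vertical almost complex structure tamed by $\Omega$.
Under \eqref{range} no virtual methods are needed \cite[Section 3.3]{U}. After
choosing reference classes and a projection $H_2(Y)\to K$, one weights $u$ by
the element of $K$ determined by $[u]$. The same rule defines twisted
coefficients for $HP$ and, through $H_2(Y)\cong H^1(Y)$, for $HM$.

The taming forms in a given class form a convex set. By Moser's argument and
Hamiltonian invariance, $CF(\Omega)$ therefore depends up to chain homotopy
equivalence only on $[\Omega]$; compare \cite{P1}. By definition,
$CF(Y,f,h,c,\tau)=CF(\Omega_{c,\tau})$ for a closed, fiberwise K\"ahler form
$\Omega_{c,\tau}$ obtained from the vortex equations. All that we need to know
about it is in \cite[Section 3.2]{U}: for a loop $u$ in $\Ph$,
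\begin{equation}\label{periods}
\ind u=\langle c_1(s_h),[u]\rangle,\qquad
\int u^*\Omega_{c,\tau}=2\pi\tau\langle c,[u]\rangle.
\end{equation}

\subsection{Invariance}

The equivalence below also follows from Y-J Lee's bifurcation analysis
\cite[Theorem 3.6]{U}. We use continuation maps in order to keep track of the
module structure.

\begin{prop}\label{invariance}
Let $\Omega^1$ be a taming form in the class $\up c_0$. Then $CF(\Omega^1)$ is
defined over $R[K]$, and $CF(Y,f,h,c,\tau)$ is chain homotopy equivalent to
$CF(\Omega^1)\otimes_{R[K]}\Lambda$, compatibly with the action of
$\mathbb{A}(Y)$ on homology.
\end{prop}

\begin{proof}
Put $\Omega^r=(1-r)\Omega_{c,\tau}+r\Omega^1$. By \eqref{periods}, its period
on a loop $u$ of index zero is $2\pi\tau(1-r)\langle c,[u]\rangle$. So a count
of solutions of fixed index is defined over $\Lambda$ whenever a bound on
$\int u^*\Omega^r$ bounds their energy, and it is defined over $R[K]$ if $r=1$.
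It suffices to show that the equivalence class of $CF(\Omega^r)$ over $\Lambda$
is locally constant in $r\in[0,1]$.

Fix $r$, and let $\Omega$ be a taming form in the class $[\Omega^r]$ with
nondegenerate generators. Choose a closed form $\sigma$ in the class
$[\Omega^1-\Omega^0]$ which vanishes on a tubular neighborhood $\mathcal N$ of
them. For small $\ep$, the form $\Omega+\ep\sigma$ is taming and cohomologous
to $\Omega^{r+\ep}$. Its vector field $X^\ep$ agrees with $X^0$ on
$\mathcal N$, and $|X^\ep-X^0|\leq C|\ep|$. By the Arzel\`a--Ascoli theorem
there is $\delta>0$ such that
\[ \|\partial_tx-X^0(x)\|_{L^2}\geq\delta \]
for every $x\in\Ph$ not contained in $\mathcal N$. In particular the generators
do not depend on small $\ep$.

Let $u$ solve $\partial_su+j_s(\partial_tu-X^{\ep(s)}(u))=0$, where $j_s$ stays
near a fixed structure compatible with $\Omega$. On each circle
$\{s\}\times S^1$,
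\[ \int_{S^1}\Omega(\partial_su,\partial_tu)\,dt\geq
\kappa\|\partial_su\|_{L^2}^2-C\|\partial_su\|_{L^2}
\|(X^{\ep(s)}-X^0)(u)\|_{L^2} \]
for a constant $\kappa>0$. The last term vanishes if $u(s,\cdot)$ lies in
$\mathcal N$. Otherwise $\|\partial_su\|_{L^2}\geq C^{-1}(\delta-C|\ep(s)|)$.
So if $\sup|\ep(s)|$ is small, then
\[ \frac\kappa2\int|\partial_su|^2\leq\int u^*\Omega. \]
The continuation maps between $CF(\Omega)$ and $CF(\Omega+\ep\sigma)$ are thus
defined over $\Lambda$. So are the usual homotopies, which show that these maps
are mutually inverse and commute with cap products.
\end{proof}

\begin{remark}
This energy bound holds for every $d$. The lack of such a bound was the reason
for using bifurcation analysis in \cite[Section 3.3]{U}, and hence for the
restriction on $d$ in \cite[Theorem 1.1]{U}.
\end{remark}

\subsection{Periodic Floer homology}\label{pfh}

Let $\omega$ be a closed, fiberwise positive form on $Y$ in the class $c_0$,
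with all closed orbits of $X_\omega$ nondegenerate. An \emph{orbit set} is a sum
$\sum m_i\gamma_i$ of distinct embedded closed orbits, with $m_i>0$,
representing $h$. There are finitely many. It is \emph{admissible} if $m_i=1$
whenever $\gamma_i$ is hyperbolic. A relative class $Z$ from $\alpha_-$ to
$\alpha_+$ has an index $I(Z)$, which is additive and satisfies
\begin{equation}\label{ambig}
I(Z)-I(Z')=\langle c_1(s_h),Z-Z'\rangle
\end{equation}
\cite[Proposition 1.6]{H}. If all multiplicities in $\alpha_\pm$ are one, then
\begin{equation}\label{Idef}
I(Z)=c_\vartheta(Z)+Q_\vartheta(Z)+\mu_\vartheta(\alpha_+)-\mu_\vartheta(\alpha_-).
\end{equation}
Here $\vartheta$ trivializes $E$ along the orbits, $c_\vartheta$ is the
relative Chern number of $E$, $Q_\vartheta$ is the relative self-intersection
number, and $\mu_\vartheta$ is the sum of the Conley--Zehnder indices.

Let $J$ be the almost complex structure on $\R\times Y$ with $J|_E=j$ and
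$J\partial_s=X_\omega$. The projection $w=s+it$ is $J$--holomorphic. A
\emph{$J$--current} is a sum of irreducible $J$--holomorphic curves with
positive multiplicities. Currents between orbit sets are required to have
finite $\omega$--area. We call a current \emph{fiber-free} if none of its
components is a fiber of $w$. We shall use the following results.

\begin{itemize}
\item[(A)] \cite[Section 9]{H}; see also \cite[Proposition 2.1]{HS}. Suppose
that the return maps are linear and $j$ is fiberwise constant near the orbits
of degree at most $d$, and that $j$ is otherwise generic. Then a fiber-free
$J$--current $C$ between arbitrary orbit sets has $I(C)\geq0$, with equality
only for unions of trivial cylinders. If the orbit sets have all multiplicities
one and $I(C)\in\{1,2\}$, then $C$ is embedded, and its normal deformation
operator $D_C$ is surjective of index $I(C)$.

\item[(B)] \cite[Lemma 9.8]{H}. A sequence of currents between fixed orbit
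sets, with bounded $\omega$--area, has a subsequence which converges to a
broken current and which eventually has the same total class. The argument
rests on Taubes's compactness theorem for currents, and allows smoothly
convergent almost complex structures.

\item[(C)] \cite[Theorems 1.1, 1.2 and 6.5]{LT}. Let $\mathcal J$ be the space
of $\R$--invariant almost complex structures which are tamed by
$ds\wedge dt+\omega$, send $\partial_s$ to $X_\omega$, and preserve $E$ along
the admissible orbit sets. For structures in a residual subset
$\mathcal J_1\subset\mathcal J$, the admissible orbit sets and the curves with
$I=1$ define a complex. It is isomorphic, with any local coefficients, to a
monopole Floer complex of $(Y,s_h)$ for a monotone perturbation of the same
sign as $\eta(h,c_0,\tau)$.
\end{itemize}

In (C) we follow \cite{U} in letting the differential run from $s=-\infty$ to
$s=+\infty$. This transposes the complex of \cite{LT}, so that it computes
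monopole homology rather than cohomology. The structure $J$ need not belong to
$\mathcal J_1$.

\section{A model for $HF$}\label{model}

\subsection{Removing elliptic orbits}

\begin{lemma}[compare \cite{CGH}]\label{hyp}
The form $\omega$ can be chosen so that each closed orbit of degree $q\leq d$
has a neighborhood $(\R\times D^2)/\bigl((t+q,z)\sim(t,\pm z)\bigr)$ on which
\begin{equation}\label{normal}
\omega=\tfrac i2\,dz\wedge d\bar z+d\im(\lambda z^2/2)\wedge dt
\end{equation}
for some $\lambda>0$. In particular these orbits are hyperbolic.
\end{lemma}

\begin{proof}
We may change the monodromy $\phi$ by Hamiltonian isotopies. Suppose that all
its periodic points of least period less than $q$ are hyperbolic. This is a
$C^1$--open condition, so we may also assume that all periodic points are
nondegenerate. Let $x$ be one of the finitely many elliptic points of least
period $q$. After a $C^1$--small perturbation, $\phi^q$ is a rotation through
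$2\pi\theta_0$, with $0<\theta_0<1$, on a disc $D$ about $x$ for which
$D,\ldots,\phi^{q-1}(D)$ are disjoint.

Choose a smooth function $\theta(r)\in(0,1)$ equal to $1/2$ near $0$ and to
$\theta_0$ near $\partial D$. Let $\psi$ be a Hamiltonian diffeomorphism,
$C^1$--close to the identity and supported in a central disc where
$\theta=1/2$, which has a hyperbolic fixed point at $0$. By composing $\phi$
with a Hamiltonian diffeomorphism supported in $D$, change the return map to
\[ z\mapsto e^{2\pi i\theta(|z|)}\psi(z). \]
Its only fixed point is $0$, which is hyperbolic. The other periodic points in
$\bigcup\phi^i(D)$ have period at least $2q$, and the orbits outside this
invariant set are unchanged. Doing this for each elliptic orbit of period $q$
completes an induction on $q$.

Once $q=d$ has been treated, a $C^1$--small perturbation makes the return maps
linear near the orbits of degree at most $d$. This gives \eqref{normal}, since
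the vector field of that form is $\partial_t+\lambda\bar z$. A last perturbation
away from these orbits makes all other orbits nondegenerate.
\end{proof}

Fix such an $\omega$. Take $j$ to be standard in the coordinates
\eqref{normal}, and generic elsewhere. The admissible orbit sets are now exactly
those which, as sections of $M$, avoid $\Delta$.

If $d<g/2$ we also require that
\begin{equation}\label{nospheres}
\text{no fiber }S^d\Sigma_t\text{ contains a rational curve.}
\end{equation}
By Abel's theorem, this says that no $\Sigma_t$ has a nonconstant meromorphic
function of degree at most $d$. Curves with such a function form a closed
analytic subset of Teichm\"uller space, of complex codimension at least
$g+2-2d>0$. So \eqref{nospheres} holds for generic $j$.

\subsection{The induced vector field}

In a chart, write $X_\omega=\partial_t+a(t,z)$. Moving every point of a divisor
along $X_\omega$ defines a continuous vector field $X$ on $M$, with
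\[ X(t)=1,\qquad X(P_l)=l\sum_i z_i^{\,l-1}a(t,z_i). \]
It is smooth off $\Delta$, but it need not be Lipschitz along $\Delta$, so the
next lemma requires an argument. Fix $p>2$ with $p(d-1)<2d$.

\begin{lemma}\label{taut}
The $W^{1,p}_{loc}$ solutions of
\begin{equation}\label{limit}
\partial_su+j\bigl(\partial_tu-X(u)\bigr)=0
\end{equation}
correspond, by sweeping out, to the fiber-free $J$--currents of degree $d$. In
particular, the sections in $\Ph$ tangent to $X$ are the orbit sets. If
$u(s,\cdot)$ converges uniformly to orbit sets as $s\to\pm\infty$, then the
current has finite $\omega$--area.
\end{lemma}

\begin{proof}
A graph $z(w)$ is $J$--holomorphic exactly when
\begin{equation}\label{graph}
\partial_sz+i\partial_tz=i\,a(t,z).
\end{equation}
So a fiber-free current gives a continuous map $u$ which solves \eqref{limit}
off a discrete set. Since $X$ is bounded, $u$ is a $W^{1,p}_{loc}$ solution.

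Conversely, let $u$ be a solution. Work over a small disc, with the points
$z_1,\ldots,z_m$ of $u(w)$ that lie in one chart. Let $r$ be the largest number
of distinct points among them, as $w$ varies in the disc, and put
\[ G=\sum_{|S|=r}\ \prod_{i<k\text{ in }S}(z_i-z_k)^2, \]
the sum being over subsets of $\{1,\ldots,m\}$. This is a polynomial in the
$P_l$, so it belongs to $W^{1,p}$. Where there are $r$ distinct points
$\zeta_i$, with multiplicities $m_i$, it equals
$\prod m_i\prod_{i<k}(\zeta_i-\zeta_k)^2$. Elsewhere it vanishes.

On $\{G\neq0\}$ the $m_i$ are locally constant and the $\zeta_i$ are locally of
class $W^{1,p}$. The equations for $P_1,\ldots,P_r$ read
\[ \sum_i m_i\,l\,\zeta_i^{\,l-1}
\bigl(\partial_s\zeta_i+\sqrt{-1}\,\partial_t\zeta_i
-\sqrt{-1}\,a(t,\zeta_i)\bigr)=0. \]
This is a Vandermonde system, so each $\zeta_i$ solves \eqref{graph}. As $a$ is
Lipschitz, it follows that $|\delbar G|\leq C|G|$ on $\{G\neq0\}$. The same
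inequality holds almost everywhere on $\{G=0\}$, where $dG$ vanishes almost
everywhere. By the similarity principle the zeros of $G$ are isolated.

Near a zero $w_0$, a cycle of $q$ branches becomes a single continuous function
after the substitution $w=w_0+\zeta^q$. Its $\delbar$--derivative is bounded,
so by elliptic regularity it defines a smooth $J$--holomorphic disc. Thus $u$
sweeps out a $J$--current. Solutions independent of $s$ give the statement about
sections.

For the last assertion, write $\omega=d\beta$ near the orbits, with $\beta$
bounded. Let $\chi(s)$ be a compactly supported cutoff function on an end, with
$|\chi'|\leq2$ and $\chi'$ supported in two unit intervals. On the current the
area form is $dA=\omega+ds\wedge dt$, and $|ds|^2dA=ds\wedge dt$. Hence
\[ \int\chi^2\omega=-2\int\chi\chi'\,ds\wedge\beta\leq
C\Bigl(2d+\int\chi^2\omega\Bigr)^{1/2}, \]
which bounds $\int\chi^2\omega$ independently of the length of the support.
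\end{proof}

We write $u_C$ for the solution corresponding to a current $C$.

\subsection{Smoothing along the diagonal}

\begin{prop}\label{smooth}
There are taming forms $\Omega_n$ in the class $\up[\omega]$, and a constant
$\kappa>0$, such that:
\begin{itemize}
\item[(i)] $\Omega_n(v,jv)\geq\kappa|v|^2$ for vertical $v$;
\item[(ii)] the vector fields $X_n=X_{\Omega_n}$ converge uniformly to $X$;
\item[(iii)] on a fixed neighborhood of the admissible orbit sets, $\Omega_n$ is
the product form induced by $\omega$, so that $X_n=X$ there;
\item[(iv)] the sections in $\Ph$ tangent to $X_n$ are exactly the admissible
orbit sets;
\item[(v)] for each smooth path $u$ between admissible orbit sets,
$\int u^*\Omega_n$ is bounded in $n$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the singular form.} Let $T$ be the pushforward of
$\frac1{d!}\sum pr_i^*\omega$ from the $d$--fold fiber product of $Y$ to $M$.
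It is a closed form with $L^1$ coefficients, in the class $\up[\omega]$. Off
$\Delta$ it is the product form. There $\iota_XT=0$, and $|v|_T^2=T(v,jv)$ is a
K\"ahler metric on the fibers. Since the map to $M$ is smooth,
$|v|\leq C|v|_T$. Let $\|T\|$ be the maximum of $|v|_T^2$ over vertical unit
vectors.

In a chart, $\omega=d(d^c\rho+H\,dt)$ for smooth functions $\rho$ and $H$, where
$d^c$ is taken in the fiber variables. So locally
$T=d(d^c\hat\rho+\hat H\,dt)$, where $\hat\rho=\sum\rho(t,z_i)$ and
$\hat H=\sum H(t,z_i)$. These two functions and all their $t$--derivatives are
continuous. On a fiber, $\|T\|$ is bounded by a multiple of the Laplacian of the
plurisubharmonic function $\hat\rho$. Integrating against a cutoff function
gives, uniformly for balls $B_r$ in the fibers,
\begin{equation}\label{lelong}
\int_{B_r}\|T\|\leq Cr^{2d-2}\operatorname*{osc}_{B_{2r}}\hat\rho=o(r^{2d-2}).
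\end{equation}

\emph{Step 2: averaging.} Let $\tilde M$ be the pullback of $M$ to $\R$. Near
an inadmissible orbit set, the charts \eqref{normal} give coordinates
$(t,P_{x,l})$ on $\tilde M$, and the deck transformation permutes the $P_{x,l}$
up to sign. Multiply the corresponding real vertical coordinate vector fields
by a cutoff function on $M$, equal to $1$ near the orbit set. Do this for each
inadmissible orbit set, using disjoint supports. Then add finitely many
vertical fields pulled back from $M$ and vanishing near these orbit sets, so as
to obtain fields $V_1,\ldots,V_L$ spanning $T^{vt}\tilde M$ everywhere.

For $\theta\in\R^L$ let $\psi_\theta$ be the time-one flow of
$V_\theta=\sum\theta_iV_i$. Let $\langle\,\cdot\,\rangle$ denote the average
over $\theta$ with respect to a smooth radial probability density supported in
the unit ball. Put
\[ \Omega_\ep=\langle\psi_{\ep\theta}^*T\rangle. \]
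This descends to $M$, since the deck transformation permutes the $V_i$ up to
sign. It is closed and cohomologous to $T$.

For each $x$, the map $\theta\mapsto\psi_\theta(x)$ is a submersion to the fiber
near $\theta=0$. So for small $\ep$ the average is given by fiberwise
integration against a smooth kernel, and $\Omega_\ep$ is smooth by the local
formula for $T$. The kernel is $O(\ep^{-2d})$ and is supported within distance
$O(\ep)$ of $x$. By \eqref{lelong},
\begin{equation}\label{small}
e(\ep):=\sup_x\ \ep^2\bigl\langle\|T\|(\psi_{\ep\theta}x)\bigr\rangle\to0
\qquad\text{as }\ep\to0.
\end{equation}

\emph{Step 3: estimates.} Write $\psi=\psi_{\ep\theta}$. For vertical $v$ put
$Q(v)=\langle|d\psi\,v|_T^2\rangle$, so that $|v|^2\leq CQ(v)$. We have
$d\psi(jv)=j\,d\psi\,v+v'$, with $v'$ vertical and $|v'|\leq C\ep|v|$.
Therefore, for small $\ep$,
\begin{equation}\label{tame}
\Omega_\ep(v,jv)\geq\tfrac12Q(v)-\tfrac12\langle|v'|_T^2\rangle
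\geq\tfrac12Q(v)-Ce(\ep)|v|^2\geq\tfrac14Q(v).
\end{equation}
This gives (i).

For (ii), fix $\delta>0$. Near a given divisor, replace $a(t,z)$ in each chart
by its constant value at the corresponding point of the divisor. This induces a
\emph{smooth} local vector field $X'$ on $M$, and $|X'-X|_T\leq\delta$ on a
small enough neighborhood. Cover $M$ by finitely many such neighborhoods. On
each, $d\psi(X')-X'\circ\psi$ is vertical, of norm at most $C_\delta\ep$. Since
$\iota_XT=0$, the Cauchy--Schwarz inequality gives
\[ |\Omega_\ep(X',v)|\leq\bigl(\delta+C_\delta e(\ep)^{1/2}\bigr)Q(v)^{1/2}
\leq2\delta\,Q(v)^{1/2} \]
for small $\ep$. Take $v=j(X'-X_{\Omega_\ep})$. Then
$\Omega_\ep(X',v)=\Omega_\ep(v,jv)$, so \eqref{tame} yields
$Q(v)^{1/2}\leq8\delta$. Hence $|X_{\Omega_\ep}-X|\leq C\delta$, with $C$
independent of $\delta$.

Next,
$\frac{d}{d\ep}\Omega_\ep=d\langle\psi_{\ep\theta}^*\iota_{V_\theta}T\rangle$.
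This primitive is smooth, and it is bounded uniformly in $\ep$ along the
admissible orbit sets, near which $T$ is smooth. Stokes' theorem gives (v).

On a tubular neighborhood of the admissible orbit sets, $\Omega_\ep\to T$
smoothly. So $\Omega_\ep-T=d\beta_\ep$ there, with $\beta_\ep\to0$ smoothly.
Subtracting $d(\chi\beta_\ep)$ for a fixed cutoff function $\chi$ achieves (iii)
and preserves (i), (ii) and (v). Let $\Omega_n$ be the resulting forms for a
sequence $\ep_n\to0$.

\emph{Step 4: generators.} By (ii), the Arzel\`a--Ascoli theorem and Lemma
\ref{taut}, the sections in $\Ph$ tangent to $X_n$ approach the orbit sets
uniformly as $n\to\infty$. Near an admissible orbit set $X_n=X$ is linear and
hyperbolic, so the only such section is the orbit set itself.

Near an inadmissible orbit set, \eqref{normal} gives
\[ T=T_0+d(\im W)\wedge dt,\qquad
W=\frac12\sum_x\lambda_x\sum_{i=1}^{m_x}z_{x,i}^2, \]
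where $T_0$ has no $dt$ component. The inner sum is $P_{x,1}^2$ if $m_x=1$, and
is the coordinate $P_{x,2}$ if $m_x\geq2$. The second case occurs, so $W$ has
no critical point on any fiber. Moreover $W$ is invariant under the deck
transformation.

On a fixed neighborhood of the orbit set, our averaging is convolution with an
even kernel in the coordinates $P_{x,l}$. It preserves $d\im W$, whose
coefficients are affine. So $X_n=\partial_t+v$, where the vertical field $v$
satisfies $\Omega_n(v,\cdot)=d\im W$ on the fibers. Thus $v\neq0$, and since $W$
is holomorphic,
\[ d\re W(X_n)=d\im W(jv)=\Omega_n(v,jv)>0. \]
So $X_n$ has no closed orbit in this neighborhood. Discarding finitely many $n$
gives (iv).
\end{proof}

\section{Indices, linearizations and orientations}\label{linear}

In this section $\alpha_\pm$ are admissible orbit sets. By Proposition
\ref{smooth}(iii), the Floer index of a path between them does not depend on
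$n$.

\begin{lemma}\label{index}
Every path $u$ from $\alpha_-$ to $\alpha_+$ has $\ind u=I([u])$.
\end{lemma}

\begin{proof}
We may assume that $u$ meets $\Delta$ transversely, and only at divisors with a
single double point. It then sweeps out an embedded surface $S$. Near a branch
point, $S$ has an equation $(z-z_0(w))^2=\delta(w)$ with $\delta$ a local
diffeomorphism. The projection from $E|_S$ to the normal bundle is an
isomorphism away from the branch points, and near them it is multiplication by
$2(z-z_0)$. The sign of this zero is the sign of the intersection with
$\Delta$. The braids at the ends have one strand each, so $Q_\vartheta$ is the
relative Euler number of the normal bundle \cite[Proposition 3.1(b)]{H}. Thus
$Q_\vartheta=c_\vartheta+u\cdot\Delta$, and \eqref{Idef} becomes
\[ I([u])=\bigl(2c_\vartheta+\mu_\vartheta(\alpha_+)
-\mu_\vartheta(\alpha_-)\bigr)+u\cdot\Delta. \]

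For a symplectic path whose endpoint has no eigenvalue on the unit circle, the
Conley--Zehnder index is the Maslov index of the loop of unstable subspaces,
since both equal the mean index. So the term in parentheses is the degree of
$E^{\otimes2}|_S$ relative to the trivializations given by the unstable lines.
In the same way, $\ind u$ is the degree of $u^*(\det T^{vt}M)^{\otimes2}$
relative to the unstable subspaces.

The differential of the quotient map $\Sigma_t^d\to S^d\Sigma_t$ induces a map
of line bundles over $M$,
\[ \bigotimes_{x\in D}E_x^{\otimes2}\to(\det T^{vt}_DM)^{\otimes2}. \]
In coordinates it is a constant multiple of the discriminant, so it vanishes to
first order on $\Delta$. It matches the two trivializations at $\alpha_\pm$.
The two degrees therefore differ by $u\cdot\Delta$, as required.
\end{proof}

Now let $C$ be a fiber-free $J$--current from $\alpha_-$ to $\alpha_+$ with
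$I(C)\in\{1,2\}$, and put $u=u_C$. By (A), $C$ is embedded. The map
$w\colon C\to\R\times S^1$ has finitely many ramification points. At one of
multiplicity $m$, with $2\leq m\leq d$, the curve is tangent to the fiber, and so
it has a parametrization
\begin{equation}\label{ram}
w=w_0+\zeta^m,\qquad z=a_1\zeta+O(|\zeta|^2),\qquad a_1\neq0.
\end{equation}

\begin{lemma}\label{lin}
The left side of \eqref{limit}, as a map from $W^{1,p}$ to $L^p$, is Fr\'echet
differentiable at $u$. Its derivative $D_u$ is surjective, and there is a
canonical isomorphism $\ker D_u\cong\ker D_C$.
\end{lemma}

\begin{proof}
Differentiability is at issue only for the term $X(u)$ near a branch value.
Consider the $m$ points given by \eqref{ram}, and put $r=|w-w_0|^{1/m}$. They
are $O(r)$, and their mutual distances are at least $r/C$. Change their power
sums, and hence their monic polynomial $\Pi$, by $O(|\xi|)$. We claim that the
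roots move by at most $C|\xi|r^{1-m}$. If $|\xi|$ is less than a small multiple
of $r^m$, this follows from Rouch\'e's theorem on circles of that radius.
Otherwise the old and new roots are all $O(|\xi|^{1/m})$, which is
$O(|\xi|r^{1-m})$.

The components of $X$ are Lipschitz functions of the roots. So near each branch
value,
\[ |X(u(w)+\xi)-X(u(w))|\leq C|\xi|\,|w-w_0|^{1/d-1}. \]
The last factor is in $L^p$ by the choice of $p$. For $w\neq w_0$, the field
$X$ is differentiable at $u(w)$. Dominated convergence now shows that
$\xi\mapsto X(u+\xi)$ is differentiable at $0$ as a map from $C^0$ to $L^p$ over
a disc about $w_0$. Thus $D_u$ exists. It is a compact perturbation of a smooth
Cauchy--Riemann operator, and it has index $I(C)$ by Lemma \ref{index}.

Away from the branch values, a section $\xi$ of $u^*T^{vt}M$ is the same thing
as a section of $E|_C$, and so as a normal vector field $\nu$ along $C$. This
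identification intertwines $D_u$ and $D_C$, since both are the linearization of
\eqref{graph}. Suppose that $\xi$ is bounded. Near a ramification point the
corresponding section of $E$ is $-\delta\Pi(z)/\Pi'(z)=O(|\zeta|^{1-m})$, while
the projection from $E$ to the normal bundle has norm $O(|\zeta|^{m-1})$. So
$\nu$ is bounded. If $D_u\xi=0$, then $\nu$ therefore extends to an element of
$\ker D_C$.

This gives an injection $\ker D_u\to\ker D_C$. By (A) the target has dimension
$I(C)=\ind D_u$. So the injection is an isomorphism and $D_u$ is surjective.
\end{proof}

Signs in $HF$ come from the coherent orientations of Floer and Hofer \cite{FH}.
Signs in $HP$ come from those of Hutchings and Taubes \cite[Section 9]{HT},
applied to the whole of $C$ with its ends ordered. Both systems are compatible
with linear gluing, for which we use the same order of factors. Both give an
operator over a closed surface its complex orientation; for $HF$ we take this
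usual normalization as part of the definition.

\begin{lemma}\label{orient}
After changing the signs of some generators, all the isomorphisms of Lemma
\ref{lin} preserve orientations.
\end{lemma}

\begin{proof}
For each admissible $\alpha$ we construct caps at both ends. Cap an orbit of
degree $q$ by a plane, which covers a plane by $\zeta\mapsto\zeta^q$. Extend $E$
over these planes, and choose Cauchy--Riemann operators $D_\alpha^\pm$ with the
asymptotic operators of $\alpha$ which equal $\delbar$ near $\zeta=0$. Their
direct images are Cauchy--Riemann operators on rank $d$ bundles over a plane.
They have the same kernels and cokernels as $D_\alpha^\pm$, and they have the
asymptotic operator of $\alpha$ as a section of $M$.

Consider an operator $D$ glued from caps and possibly from $D_C$. Let $D'$ be
glued in the same way from the direct images and from $D_u$. The two have the
same index. Choose a finite-dimensional space $\mathcal V$ of smooth sections,
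supported away from the branch values, which spans the cokernel of $D$. The
argument of Lemma \ref{lin} gives an injection
$(D')^{-1}\mathcal V\to D^{-1}\mathcal V$. Counting dimensions shows that it is
an isomorphism, and that $\mathcal V$ spans the cokernel of $D'$. We obtain an
isomorphism $\det D'\cong\det D$. These isomorphisms commute with linear gluing
up to positive factors, because gluing takes place on the ends, where the two
operators are identical.

Over a closed surface the isomorphism preserves complex orientations. Indeed,
the identification away from the branch values is complex linear. So the
construction applies continuously as the antilinear parts of both operators are
scaled to zero, with one complex space $\mathcal V$ for the whole family. At the
end of this homotopy it is complex linear.

Choose the sign of each generator $\alpha$ so that the isomorphism for
$D_\alpha^-$ preserves orientations. The closed operator
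$D_\alpha^-\#D_\alpha^+$ shows that the same holds for $D_\alpha^+$. The closed
operator $D_{\alpha_-}^-\#D_C\#D_{\alpha_+}^+$ then shows that it holds for
$D_C$.
\end{proof}

\section{Counting flowlines}\label{count}

We treat the differential and the action of $U$ together. In both theories, $U$
counts objects of index two which sweep through a point $(0,y)\in\R\times Y$.
By (A) and Sard's theorem we may choose $y$ with the following properties.
First, $(0,y)$ lies on no fiber-free $J$--current with $I\leq1$ between orbit
sets. Second, whenever it lies on such a current $C$ with $I=2$ and admissible
ends, evaluation at $(0,y)$ maps $\ker D_C$ isomorphically to the normal space,
and $(0,f(y))$ is not a branch value.

Call a flowline or a current between admissible orbit sets \emph{rigid} if its
index $k$ satisfies one of the following:
\begin{itemize}
\item $k=1$, in which case it is counted modulo translation;
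\item $k=2$, $d\neq g$, and it passes through $(0,y)$.
\end{itemize}
A \emph{rigid $J$--curve} is a rigid fiber-free $J$--current. Note that
\begin{equation}\label{toobig}
2(d-g+1)>k\qquad\text{if }d\geq g.
\end{equation}

Choose generic vertical almost complex structures $j_n$ on $M$ which converge
smoothly to $j$, fast enough that
$\Omega_n(v,j_nv)\geq\frac\kappa2|v|^2$. We may take $j_n=j$ on fixed small
tubular neighborhoods of the admissible orbit sets, since every nonconstant
flowline or sphere leaves them.

\begin{prop}\label{compact}
Any sequence of rigid flowlines $u_n$ for $(\Omega_n,j_n)$ has a subsequence
which converges in $W^{1,p}$, after translation if $k=1$, to $u_C$ for a rigid
$J$--curve $C$. There are finitely many rigid $J$--curves.
\end{prop}

\begin{proof}
We may assume that $k$ and the ends $\alpha_\pm$ are fixed. Let $u_0$ be a
smooth path with these ends. Since $[\Omega_n]=\pm\up c_1(s_h)$, equation
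\eqref{periods} gives
\[ \frac\kappa2\int|\partial_su_n|^2\leq\int u_n^*\Omega_n
=\int u_0^*\Omega_n\pm(k-\ind u_0), \]
which is bounded by Proposition \ref{smooth}(v).

The graphs of the $u_n$ in $\R\times M$ therefore have bounded area over each
unit interval in $s$. They are pseudoholomorphic for almost complex structures
which converge uniformly to the continuous structure defined by $X$ and $j$.
Gromov compactness holds for uniformly convergent continuous structures, by a
theorem of Ivashkovich and Shevchishin \cite{IS}. So any sequence of translates
has a subsequence converging on compact sets to a $W^{1,p}_{loc}$ solution of
\eqref{limit}, together with finitely many trees of spheres. The spheres are
$j$--holomorphic and lie in fibers, so each nonconstant one sweeps out a
positive multiple of $[\Sigma]$.

Fix small disjoint tubular neighborhoods of all the orbit sets in $M$. There is
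$\hbar>0$ such that, for large $n$, the section $u_n(s,\cdot)$ lies in one of
them whenever the energy of $u_n$ on $[s-1,s+1]\times S^1$ is less than $\hbar$.
Otherwise some translates would converge, without bubbling, to an
$s$--independent solution other than an orbit set, contrary to Lemma \ref{taut}.

After passing to a subsequence, there are thus finitely many sequences $s_n^i$,
whose differences diverge, such that $u_n(s,\cdot)$ lies in these neighborhoods
except within a bounded distance of some $s_n^i$. If $k=2$ we include the
constant sequence $0$ among them. The limits of $u_n(\cdot+s_n^i,\cdot)$ have
finite energy. By the same argument with smaller neighborhoods they are
asymptotic to orbit sets, possibly inadmissible, and consecutive ends match. By
Lemma \ref{taut} they are fiber-free $J$--currents $C^i$. For large $n$ we have
$[u_n]=\sum[C^i]+m[\Sigma]$, where $m\geq0$ vanishes only if there are no
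spheres. By Lemma \ref{index} and \eqref{ambig},
\begin{equation}\label{sum}
k=\sum_i I(C^i)+2m(d-g+1).
\end{equation}

If $d<g/2$, then $m=0$ by \eqref{nospheres}. If $d\geq g$, then $m=0$ by (A) and
\eqref{toobig}. It follows from (A) that exactly one level $C$ is nontrivial:
this is clear if $k=1$, and if $k=2$ the level through $(0,y)$ already has
$I\geq2$. This level is rigid.

So $u_n\to u_C$ locally uniformly, after translation if $k=1$. The coefficients
of the equations converge uniformly, so the $L^p$ elliptic estimate gives
convergence in $W^{1,p}_{loc}$. Outside a fixed compact set, $u_n$ stays near
$\alpha_\pm$. The equation there is linear, nondegenerate and independent of
$n$, so the $u_n$ decay at a uniform exponential rate. This proves convergence in
$W^{1,p}$.

The same argument applies to a sequence $u_{C_n}$ of rigid solutions of
\eqref{limit}. Indeed $\int|\partial_su_{C_n}|^2$ is at most a constant times
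$\int_{C_n}\omega$, which is determined by the ends and the index. By Lemma
\ref{lin} rigid $J$--curves are isolated, so there are finitely many.
\end{proof}

Since $X_n\to X$ only uniformly, we use degree theory in place of the implicit
function theorem.

\begin{prop}\label{degree}
Let $C$ be a rigid $J$--curve. For large $n$, the signed number of rigid
flowlines for $(\Omega_n,j_n)$ near $u_C$ equals the sign of $C$.
\end{prop}

\begin{proof}
Put $u=u_C$. Work in a chart of the Banach manifold of $W^{1,p}$ paths, centered
at a smooth path close to $u$, and trivialize the bundle of $L^p$ sections by
parallel transport. Define a smooth map $\ell$ from the chart to $\R^k$, with
$\ell(u)=0$, as follows. If $k=1$, it is the $L^2$ pairing with a smooth
compactly supported section, minus a constant, chosen so that
$d\ell(\partial_su)>0$. Every flowline near $u$ then has exactly one nearby
translate with $\ell=0$, and $d\ell$ is positive on its $s$--derivative. If
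$k=2$, it is a holomorphic defining function of the hypersurface
$\{D: y\in D\}$, evaluated at $(0,f(y))$.

Let $F_n$ and $F$ be the maps to $L^p\oplus\R^k$ given by the left sides of
\eqref{floer} and \eqref{limit} respectively, together with $\ell$. By Lemma
\ref{lin} and the choice of $y$, the derivative $dF(u)$ exists and is
invertible.

In $F_n$ and $F$, replace the vector fields by the fixed smooth field $X_1$.
This gives smooth Fredholm maps $G_n$ and $G$ of index zero, with $G_n\to G$ in
$C^1$. By adding to all of them one operator of finite rank, we may assume that
$dG(u)$ is invertible. Put $\mathcal K_n=F_n-G_n$ and $\mathcal K=F-G$. Apart
from the finite rank term, these maps involve no derivatives. By Proposition
\ref{smooth}(iii) they are supported in a fixed compact subset of the cylinder.
Hence they are continuous and compact on a small ball about $u$, and
$\mathcal K_n\to\mathcal K$ uniformly there by Proposition \ref{smooth}(ii).

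Thus $F_n\circ G_n^{-1}$ and $F\circ G^{-1}$ are compact perturbations of the
identity on a fixed ball about $G(u)$, and the former converge uniformly to the
latter. The Leray--Schauder index formula requires differentiability only at the
zero in question. It shows that $G(u)$ is an isolated zero of $F\circ G^{-1}$,
whose index is the degree $\pm1$ of $dF(u)\,dG(u)^{-1}$. By homotopy invariance,
the indices of the nearby zeros of $F_n\circ G_n^{-1}$ have the same sum for
large $n$.

These zeros are nondegenerate. The operators of the form $dG_n(u')$ or $dG(u')$
plus a compact operator, for $u'$ near $u$ and $n$ large, lie in a convex set of
Fredholm operators. Over this set the determinant line has two continuous
orientations: the coherent one, and the one determined by the invertibility of
$dG(u)$. At a nondegenerate zero, the first gives the sign of the flowline and
the second gives the Leray--Schauder index. They differ by one overall sign. So
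the signed number of flowlines is the sign of $u$, which is the sign of $C$ by
Lemma \ref{orient}.
\end{proof}

\section{Perturbing away the fibers}\label{fibers}

It remains to replace $J$ by a nearby member of $\mathcal J_1$. If $d\geq g$,
let $J_n\in\mathcal J_1$ be any sequence converging smoothly to $J$. If $d<g/2$,
adding a fiber lowers the index, and we must choose the direction of the
perturbation.

\begin{lemma}\label{nofiber}
Suppose that $d<g/2$. There are $J_n\in\mathcal J_1$, converging smoothly to
$J$, such that no limit of $J_n$--currents between orbit sets, with bounded
$\omega$--area, contains a fiber.
\end{lemma}

\begin{proof}
For $D\in S^d\Sigma_t$, the kernel of
\begin{equation}\label{secant}
H^1(\Sigma_t,\OO)\to H^1(\Sigma_t,\OO(D))
\end{equation}
is the image of $T_DS^d\Sigma_t=H^0(\OO_D(D))$ under the differential of the
Abel--Jacobi map. The union of these kernels is the image of the
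$(4d+1)$--manifold $T^{vt}M$ in the $(2g+1)$--dimensional bundle of the spaces
$H^1(\Sigma_t,\OO)$. Since $4d+2<2g+1$, a generic section of this bundle avoids
it. Represent such a section by fiberwise $(0,1)$--forms $b_t$ which vanish
along the orbits of degree at most $d$. Then $[b_t]$ has nonzero image under
\eqref{secant} for every $t$ and every effective $D$ of degree at most $d$.

Identify the plane spanned by $\partial_s$ and $X_\omega$ with $\C$ by $dw$. For
small $\ep$ define $J^\ep\in\mathcal J$ by
\[ J^\ep v=jv-2i\ep\,b(v)\qquad(v\in E), \]
so that $dw-\ep b$ has type $(1,0)$. Take positive $\ep_n\to0$, and choose
$J_n\in\mathcal J_1$ with $(J_n-J^{\ep_n})/\ep_n\to0$ smoothly. The form $\omega$
is nonnegative on $J_n$--complex lines.

Suppose that $J_n$--currents $C_n$ of bounded $\omega$--area have a limit
containing a fiber. Let $\delta_n$ be the infimum of the radii of those discs in
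$\R\times S^1$ over which $C_n$ has $\omega$--area at least
$\frac12\int_\Sigma\omega$. Then $\delta_n\to0$. Put $r_n=\max(\delta_n,\ep_n)$,
and choose such a disc of radius $2r_n$, with center $w_n=s_n+it_n$. We may
assume that $t_n\to t_0$ and that $\ep_n/r_n\to\ep_\infty\in[0,1]$.

Trivialize $Y$ near $\Sigma=\Sigma_{t_0}$ by the flow of $X_\omega$, and replace
$w$ by $(w-w_n)/r_n$. The rescaled structures converge smoothly on compact
subsets of $\C\times\Sigma$. The limit has the $(1,0)$--forms of $\Sigma$ and the
form $dw-\ep_\infty b_{t_0}$. It is integrable: if $b_{t_0}=\delbar\varphi$
locally, then $v=w-\ep_\infty\varphi$ is a holomorphic coordinate. So the limit
is the affine line bundle over $\Sigma$ with class $\ep_\infty[b_{t_0}]$, up to
sign. It compactifies to a ruled surface, smoothly $\PP^1\times\Sigma$, by adding
a section $\Sigma_\infty$.

For a large constant $L$, the form $L\omega+\frac i2dw\wedge d\bar w$ uniformly
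tames the rescaled structures. Since $w$ has degree $d$ on $C_n$, the rescaled
currents have locally bounded area. A subsequence converges to a holomorphic
current $C_\infty$ of finite, positive $\omega$--area, on which $w$ has degree
$d$. Using the Fubini--Study form in place of $\frac i2dw\wedge d\bar w$, we see
that $C_\infty$ has finite area in the ruled surface. By Bishop's theorem
\cite{Bis} its closure is an effective divisor. The intersection number of this
divisor with $\Sigma_\infty$ is $d$. So it has an irreducible component
$B\neq\Sigma_\infty$ of some degree $q\geq1$ over $\Sigma$, with
$0\leq B\cdot\Sigma_\infty\leq d$.

Suppose that $\ep_\infty>0$. Locally $B$ has an equation
$a_0v^q+a_1v^{q-1}+\cdots+a_q=0$ with holomorphic coefficients. The zeros of
$a_0$ form a divisor $D$ on $\Sigma$ of degree $B\cdot\Sigma_\infty\leq d$. The
barycenter $-a_1/(qa_0)$ of the roots is a meromorphic section of the affine
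bundle, with poles bounded by $D$. Hence $[b_{t_0}]$ lies in the kernel of
\eqref{secant}, contrary to the choice of $b$.

Suppose that $\ep_\infty=0$. Then $r_n=\delta_n$ for large $n$, so after rescaling
the $\omega$--area over every disc of radius $1/2$ is less than
$\frac12\int_\Sigma\omega$. Thus $B\subset\PP^1\times\Sigma$ is not of the form
$\{w\}\times\Sigma$. Its slices define a nonconstant holomorphic map
$\PP^1\to S^{d'}\Sigma$ with $1\leq d'\leq d$. Adding $d-d'$ fixed points
contradicts \eqref{nospheres}.
\end{proof}

\begin{prop}\label{stable}
For large $n$, the rigid $J_n$--currents are in bijection with the rigid
$J$--curves. The bijection preserves ends, relative classes and signs.
\end{prop}

\begin{proof}
There are finitely many rigid $J$--curves, and each is cut out transversely. By
the implicit function theorem each has, for large $n$, a unique nearby rigid
$J_n$--holomorphic deformation. This has the same class and sign.

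Let $C_n$ be any sequence of rigid $J_n$--currents. Their $\omega$--areas are
determined by their ends and indices, by \eqref{ambig}. So by (B) a subsequence
converges to a broken $J$--current. Equation \eqref{sum} holds, where the $C^i$
are the fiber-free parts of the levels and $m$ is the total multiplicity of the
fibers. If $d\geq g$, then $m=0$ by (A) and \eqref{toobig}. If $d<g/2$, then
$m=0$ by Lemma \ref{nofiber}. As in Proposition \ref{compact}, there is then just
one nontrivial level, and it is a rigid $J$--curve $C$.

Both $C$ and the trivial cylinders over its ends are embedded and have
multiplicity one. By Allard's regularity theorem and exponential decay on the
ends, $C_n$ is eventually the graph of a small normal section along $C$, after
translation if $k=1$. So it is the deformation found above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chain}]
Take $\omega$ from Lemma \ref{hyp}, and use $\Omega_n$, $j_n$ and $J_n$ for a
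large $n$. Part (i) is Proposition \ref{smooth}(iv), and part (ii) is Lemma
\ref{index}. By Propositions \ref{compact} and \ref{degree}, the signed number of
rigid flowlines in each relative class equals that of the rigid $J$--curves. By
Proposition \ref{stable} it equals that of the rigid $J_n$--currents. The case
$k=1$ is (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{invariance}, $HF(Y,f,h,c,\tau;A)$ is the homology of
$CF(\Omega)\otimes_{R[K]}A$. By Theorem \ref{chain}, this is the periodic Floer
complex with coefficients in $A$, for a structure in $\mathcal J_1$. By (C), its
homology is $HM(Y,s_h,\eta(h,c_0,\tau);A)$.
\end{proof}

\section{Further algebraic properties}\label{modsec}

\begin{proof}[Proof of Theorem \ref{module}]
(i) In both theories a loop in $Y$ acts by counting objects of index one,
weighted by their intersection numbers with the loop. These numbers depend only
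on the relative classes, so the actions agree by Theorem \ref{chain}(iii). If
$d\neq g$, the actions of $U$ agree by the case $k=2$ of the proof of that
theorem. Now apply Proposition \ref{invariance}.

(ii) Here the monodromy is Hamiltonian. So $HF\cong H^*(S^2\Sigma;\Q)$, and $U$
acts as quantum multiplication by a class of degree two \cite{PSS}. The surface
$S^2\Sigma$ is the blowup of the Jacobian at one point, and its only rational
curve is the exceptional one. Classes in $H^3(S^2\Sigma;\Q)\cong\Q^4$ are dual to
loops which avoid this curve, so their quantum products are ordinary cup
products. For reasons of degree they are killed by $U$. Hence $\dim\ker U\geq4$
on $HF$.

On the monopole side the perturbation is negatively monotone. By
\cite[Theorem 31.5.1]{KM} the group is isomorphic, as a $\Q[U]$--module, to
$\widehat{HM}_*(Y,s_h,c_b)$, where $c_b$ is the balanced perturbation. Consider
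the map
\[ \widehat{HM}_*(Y,s_h,c_b)\to\overline{HM}_*(Y,s_h,c_b) \]
in the long exact sequence. On its target a power of $1-U$ vanishes
\cite[Section 2.1]{CPPZ}, so $U$ is invertible there. Thus $\ker U$ lies in the
image of the third group of the sequence. By \cite[Theorem 31.1.1]{KM} that group
is the ordinary monopole Floer homology of $(Y,s_h)$. It has rank one, because
$s_h$ is the conjugate of the canonical spin$^c$ structure of $S^1\times\Sigma$
(see \cite{MW,KM}). Hence $\dim\ker U\leq1$ on $HM$.
\end{proof}

The source of this discrepancy can be seen in \eqref{sum}. When $d=g$, the fiber
through $(0,y)$, together with the trivial cylinders over any generator, is a
$J$--current of index two. It has no counterpart among the flowlines.

\end{document}
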